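\documentclass[11pt]{article}
\usepackage[hmargin=3cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\I}{\mathbb I}
\newcommand{\mc}{\mathcal}\newcommand{\mf}{\mathfrak}\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\ver}{ver}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Dist}{Dist}\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{The transfer congruence for Hecke $L$-functions\\ at every prime}
\author{Claude}
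\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the transfer congruence between Hecke $L$-values for every prime $p$, every critical infinity type, and every cyclic extension of degree $p$ of number fields containing a CM field. At ordinary primes no hypothesis on differents or class groups is needed, and the fields need not be CM. At non-ordinary primes the congruence holds, with an explicit factor, for weakly ramified extensions. If the ramification is deeper, its right hand side must be replaced by zero. The proof identifies an Eisenstein class with a Steenrod power and applies Smith theory. As an application, we decide for which Galois $p$-extensions the central value of a CM elliptic curve is a unit at a supersingular prime.
\end{abstract}

\tableofcontents

\section{Introduction}
Iwasawa theory assembles the critical values of an $L$-function, twisted by the characters of an abelian Galois group, into one element of a completed group ring. For a non-abelian Galois group the corresponding object should be a class in a $K_1$-group \cite{CFKSV}. As Kato observed, its existence forces congruences between abelian $p$-adic $L$-functions over different fields. Proving them was the analytic step in the work of Kakde \cite{Kakde} and Ritter--Weiss \cite{RW1,RW2} on totally real fields. The basic one is the transfer congruence
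\[
\mc L_M\equiv\ver(\mc L_{M'})\pmod T
\]
for a cyclic extension $M/M'$ of degree $p$, where $T$ is the ideal of traces.

For the measures of Katz \cite{Katz} and Hida--Tilouine \cite{HT}, this congruence has been studied when $M$ and $M'$ are CM fields and $p$ is odd and ordinary. Bouganis \cite{Bo1} treated CM elliptic curves under hypotheses on the class groups and the different. In \cite{Bo2} he replaced these by other conditions: among them, $p$ is unramified in the real subfield of $M'$, the extension is unramified outside $p$, and the coefficients lie in $\Z_p$. Both papers concern the part of the measure that comes from the real subfield. Kim \cite{Kim} considered the full measure, in a modified normalization. He assumed that the relative different has a totally positive generator, together with a condition on ambiguous ideal classes, and verified both for cyclotomic towers. These proofs rest on $q$-expansions. Kings and Sprang have since constructed $p$-adic $L$-functions for all fields containing a CM field, at ordinary primes in \cite{KS1} and at unramified non-ordinary primes in \cite{KS2}. We know of no earlier transfer congruence at a non-ordinary prime.

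Our main result is Theorem~\ref{thm:main}. Let $M'$ be any finite extension of a CM field, $p$ any prime, and $M/M'$ any cyclic extension of degree $p$. To a critical Hecke character of $M'$ we attach integral elements $\mc L_{M'}$ and $\mc L_M$. In the ordinary case they are twists of the usual measures. In general they interpolate the twists whose conductor at the non-ordinary primes divides an arbitrary fixed ideal, as Mazur--Tate elements do. For odd $p$ the theorem reads
\[
\mc L_M\equiv\mc E\cdot\ver(\mc L_{M'}),
\]
where $\mc E$ is an explicit product of local factors. For $p=2$ there is also an explicit unit. If no non-ordinary prime ramifies in $M/M'$, the congruence holds modulo $T$, and $\mc E=1$ once the ramified primes are put in the level. If a non-ordinary prime ramifies, then $\mc E$ can be non-zero only when the second ramification group at that prime is trivial. An example shows that the congruence without $\mc E$ is false. For some conductors at ramified non-ordinary primes we obtain the congruence only modulo $T$ and the maximal ideal of the coefficient ring. We do not treat the higher congruences needed to construct a class in $K_1$ in general.

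The proof uses a variant of the equivariant Eisenstein--Kronecker class of Kings and Sprang \cite{KS1}. The idea of that class is theirs, and our computation of it follows the pattern of theirs and of Levin's \cite{Levin}. The new observation is that a normal basis identifies the class for $M$, on the fixed locus of the Galois group, with the Steenrod power of the class for $M'$. Localization to the fixed locus then takes the place of the counting of orbits of Fourier coefficients in \cite{RW1,Bo1,Kim}. Smith theory was applied to base change of Hecke eigenvalues in a similar spirit by Treumann and Venkatesh \cite{TV}. A second new ingredient, Lemma~\ref{lem:van}, disposes of the fixed components that are created by wild ramification at non-ordinary primes.

Section~\ref{s2} sets up the integral structures. Section~\ref{s3} constructs the Eisenstein class and the $p$-adic $L$-functions. Section~\ref{s4} states and proves the congruence, and Section~\ref{s5} gives applications.

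\section{CM abelian schemes and test vectors}\label{s2}

\subsection{Abelian schemes attached to lattices}
Fix a prime $p$ and a valuation ring $R$ of $\overline\Q\subset\C$ above $p$. Let $\mf m$ be its maximal ideal, $\F$ its residue field, and $v_p$ its valuation with $v_p(p)=1$. Rational powers of positive numbers are taken positive. An embedding $\sigma$ of a number field \emph{induces} the prime $\sigma^{-1}(\mf m)$. We write $\mf d_M$ for the absolute different of $M$ and $\I_M$ for the group of finite ideles.

Fix a CM field $K$ with a CM type $\Sigma$, and an abelian scheme $A/R$ with $\mc O_K$-action such that $A(\C)=\C^\Sigma/\mc O_K$. Let $E\to A$ be its universal vector extension. For a prime $\mf p\mid p$ of $K$, the \emph{slope} $\nu_{\mf p}$ is the proportion of the embeddings inducing $\mf p$ that lie in $\Sigma$. Thus
\begin{equation}\label{eq:unit}
\prod_{\sigma\in\Sigma}\sigma(x)\prod_{\mf p\mid p}|x|_{\mf p}^{\nu_{\mf p}}\in R^\times\qquad(x\in K^\times).
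\end{equation}
The group $A_\F[\mf p^\infty]$ is isoclinic of slope $\nu_{\mf p}$. So $A[\mf p^\infty]$ is \'etale if $\nu_{\mf p}=0$ and multiplicative if $\nu_{\mf p}=1$. Otherwise it is connected with connected dual, and we call $\mf p$, and every prime above it, \emph{supersingular}. The type $\Sigma$ is $p$-ordinary exactly when there is no such prime.

Let $V$ be a finite product of finite extensions of $K$. Let $\Sigma_V$ be the set of homomorphisms $V\to\C$ extending an element of $\Sigma$, and put $d=|\Sigma_V|$. A quantity indexed by $\Sigma$ is also indexed by $\Sigma_V$, by restriction. On $V\otimes_\Q\C$ we use the linear coordinates $z_\sigma(x)=\sigma(x)$ and $w_\sigma(x)=\overline{\sigma(x)}$, for $x\in V$ and $\sigma\in\Sigma_V$. For an $\mc O_K$-lattice $\Lambda\subset V$ put $A_\Lambda=\Lambda\otimes_{\mc O_K}A$ and $E_\Lambda=\Lambda\otimes_{\mc O_K}E$. On complex points the projection $\pi\colon E_\Lambda\to A_\Lambda$ is
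\[
(V\otimes\C)/\Lambda\longrightarrow\C^{\Sigma_V}/\Lambda,\qquad(z,w)\mapsto z .
\]
For a prime $\mf q$ of $K$, let $e_{\mf q}$ be the standard additive character of $V_{\mf q}$, defined by the trace. Give $V_{\mf q}$ the self-dual measure, and put
\[
c(\Lambda)=\prod_{\mf p\mid p}\vol(\Lambda_{\mf p})^{-\nu_{\mf p}}.
\]

\begin{lemma}\label{lem:omega}
There is $\Omega_0\in\C^\times$ such that for all $V$ and $\Lambda$
\[
c(\Lambda)H^0(A_\Lambda,\Omega^d)=\omega_V,\qquad\text{where }\ \omega_V:=R\,\Omega_0^{[V:K]}\textstyle\bigwedge_\sigma dz_\sigma .
\]
\end{lemma}
\begin{proof}
Define $\Omega_0$ by the case $\Lambda=\mc O_K$. The formula then holds for $\mc O_K^n\subset K^n$. It depends only on $\Lambda\otimes\Z_{(p)}$, so we may assume that $\Lambda$ has a basis, of discriminant $x\in K^\times$. The resulting isomorphism $K^n\to V$ multiplies $\bigwedge dz_\sigma$ by a square root of $\prod_{\sigma\in\Sigma}\sigma(x)$, and volumes by $|x|_{\mf p}^{1/2}$. Now use \eqref{eq:unit}.
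\end{proof}

For $\sigma\in\Sigma$ choose $\Omega_\sigma$ so that $\Omega_\sigma^{-1}\partial/\partial z_\sigma$ generates the $\sigma$-eigenline of $\Lie E_{\mf d_K^{-1}}$. Choose $\Omega'_\sigma$ so that $w_\sigma/\Omega'_\sigma$ generates the $\bar\sigma$-eigenline of the linear forms on the vector group $\ker(E\to A)$.

\subsection{Test vectors}\label{ss:test}
Fix disjoint non-empty finite sets $S_0,S_1$ of primes of $K$, such that the primes above $p$ in $S_i$ are exactly those of slope $i$. Put $S=S_0\cup S_1$. A \emph{level} is a pair $(\Lambda,\xi)$, where $\xi$ is a non-trivial character of $\prod_{\mf q\in S_1}\Lambda_{\mf q}$.

Choose an ideal $\mf n$ supported on $S_1$ with $\xi(\mf n\Lambda)=1$. The kernel of $A_{\mf n\Lambda}\to A_\Lambda$ is diagonalizable. The functions on $A_{\mf n\Lambda}$ with $f(z+\lambda)=\xi(\lambda)^{-1}f(z)$ therefore form a torsion line bundle $\mc P$ on $A_\Lambda$ that is non-trivial on each fibre. Such a bundle has no cohomology \cite[\S8]{Mumford}. The sheaf
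\[
\mc F=\mc P\otimes\pi_*\mc O_{E_\Lambda}\otimes_R\omega_V
\]
is a union of iterated extensions of copies of $\mc P$, so
\begin{equation}\label{eq:acyclic}
H^*(A_\Lambda,\mc F)=0 .
\end{equation}
We regard $\omega_V$ and $\mc F$ as complexes placed in degree $d$. With this convention exterior products obey the Koszul sign rule, and all the classes below have even degree.

Let $\mc G$ be the commutative extension of $E_\Lambda$ by $\mathbb G_m$ defined by $\mc P$. Its invariant differential operators act on $\mc F$. Over $\C$, the elements of $\Lie\mc G$ act as linear combinations of $1$, the $\partial/\partial z_\sigma$ and the $\partial/\partial w_\sigma$.

Let $D$ be an open and closed subscheme of some $A_\Lambda[n]$ that does not meet the zero section. It is finite, flat, and locally defined by a regular sequence of length $d$. Koszul complexes show that $H^i_D(A_\Lambda,\mc F)=0$ for $i\ne2d$, and that
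\[
\mc H_D=H^{2d}_D(A_\Lambda,\mc F)
\]
is $R$-flat and commutes with base change. For a product of levels they also give $\mc H_{D_1\times D_2}=\mc H_{D_1}\otimes_R\mc H_{D_2}$.

We describe elements of $\mc H_D\otimes\C$ by currents. Put $\delta_\sigma=d(dz_\sigma/z_\sigma)$ and $\delta=\prod_\sigma\delta_\sigma$. Up to sign, $\delta$ is the algebraic fundamental class of the origin. Let $\phi\colon V\to\C$ satisfy $\phi(x+\lambda)=\xi(\lambda)\phi(x)$ for $\lambda\in\Lambda$. Suppose that it is supported on finitely many cosets of $\Lambda$, each non-zero in $\prod_{\mf q\in S_0}V_{\mf q}/\Lambda_{\mf q}$. Since the $S_0$-torsion is \'etale, the corresponding sections lie in some $D$. For a polynomial $F$ in variables $\partial_\sigma,W_\sigma$ $(\sigma\in\Sigma_V)$, define the \emph{test vector}
\begin{equation}\label{eq:vector}
[F,\phi]=\sum_{x\in V}\phi(x)\,F\Big(-\frac1{\Omega_\sigma}\frac{\partial}{\partial z_\sigma},\ \frac{w_\sigma+\overline{\sigma(x)}}{\Omega'_\sigma}\Big)\,\delta(z+x).
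\end{equation}
It is \emph{integral} if it lies in some $\mc H_D$. Test vectors are compatible with tensor products. They are unchanged by pull-back to a sublattice that agrees with $\Lambda$ at $S$, and this pull-back preserves integrality.

Call $\phi$ \emph{elementary} if its support is one coset $x+\Lambda$ and its values there lie in $c(\Lambda)R^\times$. In this case let $\mc R(\phi)\subset\C[\partial,W]$ be the $R$-algebra with the following two kinds of \emph{generators}. The first are the polynomials of degree at most one in $\partial$ that become elements of $\Lie\mc G$ under the substitution in \eqref{eq:vector}. The second are those of degree at most one in $W$ that become regular functions on the fibre of $E_\Lambda$ over the section $-x$.

\begin{lemma}\label{lem:R}
Let $\phi$ be elementary.
\begin{enumerate}
\item[(i)] If $F\in\mc R(\phi)$, then $[F,\phi]$ is integral.
\item[(ii)] We have $\mc R(\phi_1\otimes\phi_2)=\mc R(\phi_1)\otimes\mc R(\phi_2)$. The ring $\mc R(\phi)$ does not change if $\Lambda$ and $x$ are altered at primes outside $S$ that do not divide $p$.
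\item[(iii)] Let $V=M$ be a field, and let $\mf a,\mf b$ be fractional ideals with $\mf a\mf d_M^{-1}\subset\ker(\xi|_\Lambda)$ and $x+\Lambda\subset\mf b$. Then the elements of $\sigma(\mf a)R\,\partial_\sigma$ and $\bar\sigma(\mf b^{-1})R\,W_\sigma$ are generators.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:omega}, $[1,\phi]$ is the fundamental class of the section $-x$ multiplied by a generator of $c(\Lambda)\mc P$. Multiplication by a regular function on the fibre and the action of $\Lie\mc G$ preserve integrality. This proves (i).

In a product, each generator is a sum of generators for the factors. The alterations in (ii) amount to isogenies of degree prime to $p$ and translations by torsion sections of $E_\Lambda$ of order prime to $p$. This proves (ii).

For (iii), the vector $\partial/\partial z_\sigma$ is the tensor product of $\partial/\partial z_{\sigma|K}$ with the idempotent of $M\otimes_{K,\sigma}\overline\Q$ belonging to $\sigma$. That idempotent lies in $\mf d_{M/K}^{-1}\otimes R$. Hence $\sigma(\mf a)\Omega_\sigma^{-1}\partial/\partial z_\sigma\subset\Lie E_{\mf a\mf d_M^{-1}}$. Since $\mc P$ becomes trivial on $A_{\mf a\mf d_M^{-1}}$, the map $E_{\mf a\mf d_M^{-1}}\to E_\Lambda$ lifts to $\mc G$. Likewise $\bar\sigma(\mf b^{-1})w_\sigma/\Omega'_\sigma$ consists of regular functions on the zero fibre of $E_{\mf b}$, and the fibre of $E_\Lambda$ over $-x$ maps to that fibre.
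\end{proof}

\section{Eisenstein classes and $p$-adic $L$-functions}\label{s3}

\subsection{The Eisenstein class}
We write $H^*_C(X,\Pi;-)$ for $\Pi$-equivariant sheaf cohomology with supports in $C$. Let $\Pi$ be a group of $K$-linear automorphisms of $V$ preserving $(\Lambda,\xi)$ and $D$. Let $\mc D\subset\mc H_D$ be a finitely generated, hence free, $\Pi$-stable submodule. Every finite subset of $\mc H_D$ lies in such a submodule: bound the order along $D$ and the degree in $w$.

Pull $\mc F$ back to the product $\R\times A_\Lambda$ of the real line with the Zariski space of $A_\Lambda$. Here $\Pi$ acts trivially on $\R$. Consider the closed set
\[
C=([0,1]\times A_\Lambda)\cup([0,\infty)\times D).
\]
By \eqref{eq:acyclic} and homotopy invariance, there is no cohomology with supports in $[0,1]\times A_\Lambda$. Restriction to $(1,\infty)\times A_\Lambda$ thus gives $H^*_C(\R\times A_\Lambda,\mc F)=H^*_D(A_\Lambda,\mc F)$, which is concentrated in degree $2d$. Consequently
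\begin{equation}\label{eq:unique}
H^{2d}_C(\R\times A_\Lambda,\Pi;\mc D^\vee\otimes\mc F)=\mathrm{Hom}_\Pi(\mc D,\mc H_D).
\end{equation}
Let $\Xi$ be the class corresponding to the inclusion. Evaluating along the zero section of $E_\Lambda$, where $\mc P$ is canonically trivial, we obtain the \emph{Eisenstein class}
\[
\Theta\in H^{2d}_{[0,1]}(\R,\Pi;\mc D^\vee\otimes\omega_V).
\]
By \eqref{eq:unique}, it is compatible with restricting $\Pi$ or $\mc D$, with enlarging $D$, with shrinking $\Lambda$ outside $S$, and with isomorphisms of the data.

Now let $V=M$ be a field and $Y=\R_{>0}^{\Sigma_M}$. An element $m\in M^\times$ acts on $Y$ by $t_\sigma\mapsto|\sigma(m)|^{-2}t_\sigma$. Let $\Gamma\subset\mc O_M^\times$ be torsion-free of finite index, preserving the level. Let $\bt\ne0$ be an integral test vector on which $\Gamma$ acts by the same character as on $\omega_M$. Take $\mc D=R\bt$ and pull $\Theta$ back along $t\mapsto\frac1d\log\prod t_\sigma$. By Dirichlet's unit theorem we get a class
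\[
\Theta(\bt)\in H^{2d}_c(Y/\Gamma,\omega(\bt)),\qquad\omega(\bt)=(R\bt)^\vee\otimes\omega_M .
\]
A translation of $\R$ does not change it. Integration identifies this group with $R$. We normalize it so that the form
\[
\bt^\vee\otimes\Omega_0^{[M:K]}f(t)\prod_\sigma(dt_\sigma\wedge dz_\sigma)
\]
has integral $\int f\prod dt_\sigma$. No ordering of $\Sigma_M$ is involved. Put $I(\bt)=\int\Theta(\bt)\in R$.

\subsection{Computation of the integral}
Fix integers $k_\sigma\ge1$ and $j_\sigma\ge0$ for $\sigma\in\Sigma$. We use multi-index notation over $\Sigma_M$, and put
\[
\Omega=\Omega_0\prod_{\sigma\in\Sigma}\frac{\Omega_\sigma^{k_\sigma-1}(\Omega'_\sigma)^{j_\sigma}}{(k_\sigma-1)!}.
\]

\begin{proposition}\label{prop:int}
Let $\bt=[\partial^{k-1}W^j,\phi]$ be integral. Suppose that $\phi$ is $\Gamma$-invariant and that $\bar\gamma^j\gamma^{-k}=1$ for $\gamma\in\Gamma$. Then
\[
I(\bt)=\Omega^{-[M:K]}\sum_{x\in M^\times/\Gamma}\phi(x)\,\bar x^{j}x^{-k}\,|N_{M/\Q}x|^{-s}\ \Big|_{s=0}.
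\]
\end{proposition}
\begin{proof}
Choose a smooth function $g$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes on $[1,\infty)$. On $Y\times\C^{\Sigma_M}$ put
\[
\lambda_\sigma=g(t_\sigma|z_\sigma|^2)\frac{dz_\sigma}{z_\sigma},\qquad
\kappa_\sigma=-g'(t_\sigma|z_\sigma|^2)(\bar z_\sigma dt_\sigma+t_\sigma d\bar z_\sigma)\wedge dz_\sigma .
\]
Then $d\lambda_\sigma=\delta_\sigma-\kappa_\sigma$. Number the embeddings, and put $\kappa=\prod\kappa_i$ and $\lambda=\sum_i\delta_1\cdots\delta_{i-1}\lambda_i\kappa_{i+1}\cdots\kappa_d$. These currents are $M^\times$-invariant, they are supported where all $t_\sigma|z_\sigma|^2\le1$, and $d\lambda=\delta-\kappa$. Define $\kappa_\bt$ and $\lambda_\bt$ by replacing $\delta$ with $\kappa$ and $\lambda$ in \eqref{eq:vector}. The sums are locally finite, and $d\lambda_\bt=\bt-\kappa_\bt$, where $d$ treats $w$ as a constant.

Write $t=r_0ry$, with $r>0$, $y\in Y^1=\{\prod y_\sigma=1\}$, and a large constant $r_0$. The norms of the elements in the support of $\phi$ are bounded away from zero. So we can choose $r_0$ such that $\lambda_\bt$ vanishes near $z=0$ for $r\ge1/3$.

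Next let $r\to0$. Up to powers of $r$ and polynomials in $w-\bar z$, the coefficients of $\kappa_\bt$ are sums $\sum_x\phi(x)f(y,\sqrt r(z+x))$, with $f$ smooth and compactly supported in the second variable. Since $\xi\ne1$, the frequency zero does not occur in the Poisson formula for such a sum. Hence $\kappa_\bt$ and its derivatives decay faster than any power of $r$. Thus $\kappa_\bt$ extends smoothly by zero to $r\le0$.

Let $b(r)$ be smooth, equal to $0$ for $r\le1/2$ and to $1$ for $r\ge1$. The current
\[
\kappa_\bt+d(b\lambda_\bt)\quad\text{on }\ \R\times Y^1\times A_\Lambda(\C)
\]
is closed, is supported above $C$, transforms under $\Gamma$ as $\bt$ does, and equals $\bt$ for $r>1$. By the Poincar\'e and Dolbeault lemmas, the currents divisible by $\bigwedge dz_\sigma$, with coefficients in $\mc P\otimes\pi_*\mc O_{E_\Lambda}$, resolve the pull-back of $\mc F^{\rm an}$. The argument for \eqref{eq:unique} applies to this space too. So our current represents the pull-back of $\Xi$.

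Near $z=0$ the current is the smooth form $\kappa_\bt$. Evaluating at $z=w=0$, we find that $\Omega^{[M:K]}I(\bt)$ is the value at $s=0$ of the entire function
\[
\int_{Y/\Gamma}\sum_{x}\phi(x)\bar x^{j+k}\prod_{\sigma\in\Sigma_M}\frac{(-1)^{k_\sigma}}{(k_\sigma-1)!}\,g^{(k_\sigma)}(t_\sigma|\sigma(x)|^2)\,t_\sigma^{k_\sigma-1+s}\,dt_\sigma .
\]
For large $\mathrm{Re}(s)$ this unfolds to the Dirichlet series in the statement, multiplied by
\[
\prod_\sigma\frac{(-1)^{k_\sigma}}{(k_\sigma-1)!}\int_0^\infty g^{(k_\sigma)}(t)\,t^{k_\sigma-1+s}\,dt .
\]
Integration by parts shows that each factor equals $1$ at $s=0$.
\end{proof}

\subsection{$p$-adic $L$-functions}\label{ss:L}
A Hecke character of $M$ of \emph{type $(k,j)$} is a homomorphism $\psi\colon\I_M\to\overline\Q^\times$ with open kernel such that $\psi(x)=\bar x^jx^{-k}$ on $M^\times$. Every Hecke character of a totally imaginary field for which $s=0$ is critical has this form, for some $(K,\Sigma)$; see \cite[\S1.1]{KS1}. Let $\mf f$ be an ideal of $\mc O_M$ supported on supersingular primes, and suppose that the conductor of $\psi$ divides $\mf f$ away from $S$.

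We consider subgroups $U=\prod U_{\mf q}$ of $\I_M$ of the following form. For $\mf q\notin S$, $U_{\mf q}$ is the group of units congruent to $1$ modulo $\mf f$. For $\mf q\in S$, $U_{\mf q}=1+B_{\mf q}$, where $B_{\mf q}\subset\mf q\mc O_{M,\mf q}$ is an $\mc O_{K,\mf q}$-lattice with $B_{\mf q}^2\subset\mf qB_{\mf q}$. We take the $B_{\mf q}$ so small that $\psi(U)=1$ and $\Gamma=M^\times\cap U$ is torsion-free. Put
\[
Z(U)=M^\times\backslash\I_M/U,\qquad Z_M=\varprojlim Z(U).
\]
Thus $Z_M$ is the ray class group of conductor $\mf f\prod_{\mf q\in S}\mf q^\infty$.

Define $\phi=\bigotimes\phi_{\mf q}$ on the finite adeles of $M$ by
\[
\phi_{\mf q}=\begin{cases}
\mathbf 1_{1+\mf f\mc O_{M,\mf q}}&\mf q\notin S,\\
\mathbf 1_{U_{\mf q}}&\mf q\in S_0,\\
\vol(B_{\mf q})\,e_{\mf q}^{-1}\,\mathbf 1_{B_{\mf q}^\perp}&\mf q\in S_1 .
\end{cases}
\]
In the last case the Fourier transform of $\phi_{\mf q}$ is $\mathbf 1_{U_{\mf q}}$. So $\phi$ is $U$-invariant. Put
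\begin{equation}\label{eq:cM}
c_M=\prod_\sigma p^{\,k_\sigma v_p(\sigma\mf f)+(k_\sigma-\frac12)v_p(\sigma\mf d_M)},
\end{equation}
where $\sigma$ runs over the elements of $\Sigma_M$ that induce supersingular primes. For $a\in\I_M/U$ put
\[
\bt_a=c_M\,\psi(a)\,[\partial^{k-1}W^j,\phi(a\,\cdot)].
\]

\begin{lemma}\label{lem:ta}
Let $\mf e$ be the supersingular part of $\mf f\mf d_M$. Regarding $a$ as an ideal, put $\alpha_\sigma=p^{v_p(\sigma(a^{-1}\mf e))}$ and $\alpha'_\sigma=p^{v_p(\bar\sigma(a))}$. Then $\bt_a=[F_a,\phi_a]$, where $\phi_a$ is an elementary multiple of $\phi(a\,\cdot)$ and
\[
F_a=\prod_{\sigma\in\Sigma_M}(\alpha_\sigma\partial_\sigma)^{k_\sigma-1}(\alpha'_\sigma W_\sigma)^{j_\sigma}
\]
is a product of generators of $\mc R(\phi_a)$. In particular $\bt_a$ is integral.
\end{lemma}
\begin{proof}
By finiteness of the class number, $v_p(\psi(a))=\sum_\sigma\big(j_\sigma v_p(\bar\sigma a)-k_\sigma v_p(\sigma a)\big)$. The constant $\phi_a/\phi(a\,\cdot)$ therefore has valuation
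\[
\sum_{\sigma\text{ as in }\eqref{eq:cM}}\big(v_p(\sigma\mf f)+\tfrac12v_p(\sigma\mf d_M)\big)-\sum_{\sigma\in\Sigma_M}v_p(\sigma a).
\]
Adding the valuations of the factors $\vol(B_{\mf q})=\vol(B_{\mf q}^\perp)^{-1}$ gives $v_p(c(\Lambda))$, where $\Lambda$ is the lattice of $\phi(a\,\cdot)$. So $\phi_a$ is elementary.

In Lemma~\ref{lem:R}(iii) we may take $\mf a$ equal to $a^{-1}\mf e$ at $S_1$ and at the supersingular primes, and $\mf b$ equal to $a^{-1}\mc O_M$ outside $S_1$. This suffices, because $\sigma$ never induces a prime of slope $0$ and $\bar\sigma$ never induces one of slope $1$.
\end{proof}

\begin{proposition}\label{prop:L}
The elements $\sum_{a\in Z(U)}I(\bt_a)[a]$ define an element $\mc L_M\in R[[Z_M]]$. For every character $\chi$ of $Z_M$ of finite order,
\begin{equation}\label{eq:interp}
\chi(\mc L_M)=\frac{c_M}{\Omega^{[M:K]}}\;L^{S_0\mf f}(\psi\chi,0)\prod_{v\mid S_1}\frac1{\epsilon(0,\psi_v\chi_v,e_v)\,L(1,\psi_v^{-1}\chi_v^{-1})}.
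\end{equation}
Here the superscript removes the Euler factors above $S_0$ and at $\mf f$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:int}, $I(\bt_a)$ depends only on the class of $a$, and
\[
\sum_{a\in Z(U)}I(\bt_a)\chi(a)=\frac{c_M}{\Omega^{[M:K]}}\sum_{b\in\I_M/U}\phi(b)\,\psi\chi(b)\,|b|^s\ \Big|_{s=0}.
\]
The last sum is an Euler product. Its factors above $S_0$ and at $\mf f$ equal $1$. By Tate's local functional equation, its factor at $\mf q\in S_1$ is $\prod_{v\mid\mf q}\gamma(s,\psi_v\chi_v,e_v)^{-1}$. This gives \eqref{eq:interp}. The right hand side does not depend on $U$, so the elements are compatible.
\end{proof}

\begin{remark}\label{rmk:norm}
Suppose that $\Sigma$ is $p$-ordinary. Then $\mf f=1$ and $c_M=1$. Up to normalization, \eqref{eq:interp} is the interpolation formula for the twist by $\psi$ of the measures of \cite{Katz,HT,KS1}. The normalization in \cite[\S3.8]{Kim} contains in addition a constant, a group element depending on a polarization, and a modification factor $\mc C$. Our congruence concerns the measure without these factors.
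\end{remark}

\section{Transfer congruence}\label{s4}

\subsection{Statement of the main theorem}
Let $M'$ be a finite extension of $K$, and let $M/M'$ be cyclic of degree $p$, with group $G=\langle\tau\rangle$. Objects attached to $M'$ carry a prime. Let $\mf f$ be a $G$-stable ideal of $\mc O_M$ supported on supersingular primes, and put $\mf f'=\mf f\cap M'$. Let $\psi'$ be a Hecke character of $M'$ of type $(k,j)$, and put $\psi=\psi'\circ N_{M/M'}$. We take $S$ and $\mf f$ large enough for $\mc L_{M'}$ and $\mc L_M$ to be defined.

For an ideal $J\ni p$ of $R$, let $T(J)$ be the set of $\lambda\in R[[Z_M]]^G$ with the following property: for every $G$-stable $U$, the coefficients of $\lambda$ at the points of $Z(U)^G$ lie in $J$. It is enough to check this for a cofinal family of $U$. The ideal $T=T(pR)$ is the image of $\sum_{g\in G}g$ on $R[[Z_M]]$. This is clear at each finite level, and it passes to the limit because the kernels $(\tau-1)R[Z(U)]$ form a surjective system.

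The inclusion of ideles induces the transfer $\ver\colon Z_{M'}\to Z_M^G$. As is required in $K_1$-theory for coefficients larger than $\Z_p$, we extend it semilinearly:
\[
\ver\Big(\sum a_z[z]\Big)=\sum a_z^p\,[\ver z].
\]
This gives a ring homomorphism $R[[Z_{M'}]]\to R[[Z_M]]^G/T$.

Let $\mf P$ be a prime of $M$ that ramifies in $M/M'$ and does not lie above $S$. Let $\varpi$ be a uniformizer at $\mf P$ and $m_{\mf P}$ the exponent of $\mf P$ in $\mf f$. If $m_{\mf P}=0$, put $X_{\mf P}=\psi(\varpi)[\varpi]$. If $\mf P\mid p$, then $\mf P$ is supersingular, and its exponent in $\mf d_{M/M'}$ is $(h+1)(p-1)$ with $h\ge1$. We call $\mf P$ \emph{weakly ramified} if $h=1$. Define
\[
\mc E_{\mf P}=\begin{cases}
1+X_{\mf P}+\dots+X_{\mf P}^{p-1}&\text{if }\mf P\nmid p,\\
X_{\mf P}^{p-1}&\text{if }\mf P\mid p\text{ is weakly ramified and }m_{\mf P}=0,\\
1&\text{if }\mf P\mid p\text{ is weakly ramified and }m_{\mf P}\equiv1\bmod p,\\
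0&\text{otherwise,}
\end{cases}
\]
and
\[
\mc E=\frac{c_M}{c_{M'}^{\,p}}\prod_{\mf P}\mc E_{\mf P}.
\]
This element is integral. Indeed, unramified primes contribute nothing to $c_M/c_{M'}^p$. In the third case the total contribution of $\mf P$ to $\mc E$ has valuation $(p-1)v_p(\varpi)\sum(k_\sigma-1)$, summed over the $\sigma\in\Sigma_M$ inducing $\mf P$. In the second case one adds $(p-1)v_p(\varpi)\sum j_\sigma$, summed over the $\sigma$ for which $\bar\sigma$ induces $\mf P$. For $(k,j)=(1,0)$ both contributions are units.

\begin{theorem}\label{thm:main}
With the notation above,
\begin{equation}\label{eq:main}
u\,\mc L_M\equiv\mc E\cdot\ver(\mc L_{M'})\pmod{T(\mf m)}.
\end{equation}
Here $u=1$ if $p$ is odd or $\mc E=0$, and otherwise $u$ is the unit \eqref{eq:u}. The congruence holds modulo $T$ in each of the following cases.
\begin{enumerate}
\item[(a)] No supersingular prime ramifies in $M/M'$. This includes every $p$-ordinary $\Sigma$.
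\item[(b)] Every ramified supersingular prime $\mf P$ is weakly ramified, with $m_{\mf P}>1$ and $m_{\mf P}\equiv1\bmod p$.
\item[(c)] The prime $p$ is unramified in $K$, and $\mf f=1$.
\end{enumerate}
\end{theorem}

Each coefficient of $\mc L_M$ is an integral over a manifold. At a $G$-fixed class, $G$ acts on that manifold, and modulo $p$ the integral is a sum over the components of the fixed locus. The next three subsections prepare the computation of these contributions.

\subsection{A normal basis}\label{ss:basis}
The following fact is well known; compare \cite{Koeck}.

\begin{lemma}\label{lem:ideal}
Let $\mf P\mid p$ be ramified in $M/M'$. The ideal $\mf P^i$ of $M_{\mf P}$ is cohomologically trivial if $h=1$ and $i\equiv1\bmod p$. Otherwise $\widehat H^{-1}(G,\mf P^i)\ne0$.
\end{lemma}
\begin{proof}
The Herbrand quotient is $1$. The invariants of $\mf P^i$ have exponent $\lceil i/p\rceil$, and its trace has exponent $\lfloor(i+(h+1)(p-1))/p\rfloor$ by \cite[V, \S3]{Serre}. These agree exactly when $h(p-1)\le p\lceil i/p\rceil-i$.
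\end{proof}

Let $v$ be a supersingular prime of $M'$ that is unramified or weakly ramified in $M$. The lattice $\mf A_v=\mf d_{M/M'}^{-1/2}\mc O_{M,v}$ is $\mc O_{M,v}$ or $\mf P^{1-p}$. It is self-dual for $\Tr=\Tr_{M/M'}$, and its trace is $\mc O_{M',v}$. Any element of $\mf A_v$ of trace $1$ generates it freely over $\mc O_{M',v}[G]$. To see this, note that $1\notin v\mf A_v$, and that every non-zero ideal of $(\mc O_{M'}/v)[G]$ contains $\sum g$.

By weak approximation, choose a normal basis element $\beta\in M$ with $\Tr\beta=1$ that lies in all these $\mf A_v$. We identify
\[
(M')^p=M,\qquad(x_g)_{g\in G}\mapsto\sum x_g\,g\beta .
\]
The diagonal is then the usual inclusion of $M'$, and the sum of the coordinates is the trace. The dual basis is generated by an element $\beta^*$, also of trace $1$.

Choose an extension $\tilde\sigma$ to $M$ of each $\sigma\in\Sigma_{M'}$. The embeddings $\tilde\sigma g^{-1}$ identify $Y$ with $(Y')^p$, with $G$ permuting the factors. Put
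\[
\Delta=\det(g_1^{-1}g_2\beta)_{g_1,g_2\in G},\qquad\Delta^\Sigma=\prod_{\sigma\in\Sigma_{M'}}\tilde\sigma(\Delta).
\]
The form $\prod(dt_\sigma\wedge dz_\sigma)$ for $M$ is $\Delta^\Sigma$ times the one for $(M')^p$. So integral vectors and elementary functions for $M$ are $\Delta^\Sigma$ times those for $(M')^p$. The measure on $M_{\mf q}$ is $|\Delta^2|_{\mf q}^{1/2}$ times the product measure, where $|\cdot|_{\mf q}$ is the modulus on $M'_{\mf q}$. Put
\begin{equation}\label{eq:u}
u_\beta=\Delta^\Sigma\prod_{\mf q\in S_1}|\Delta^2|_{\mf q}^{1/2}.
\end{equation}

\begin{lemma}\label{lem:u}
Suppose that $\mc E\ne0$. Then $u_\beta^2\equiv1\bmod p$. If $p$ is odd, then $u_\beta\equiv1\bmod p$.
\end{lemma}
\begin{proof}
We have $\Delta=\prod_\eta r_\eta$, where $\eta$ runs over the characters of $G$ and $r_\eta=\sum_g\eta(g)g\beta$. Note that $r_1=1$.

Let $\sigma$ induce a supersingular prime $v$. Then $r_\eta r_{\bar\eta}=\eta(y)$, where $y=\sum_g\Tr(\beta\cdot g\beta)\,g$ lies in $\mc O_{M',v}[G]$ and has augmentation $1$. So $\Delta^2$ is the norm of $y$, and is $1$ modulo $p$. For odd $p$, $\Delta$ itself is a product of numbers $\eta(y)\equiv1\bmod\mf m$. Hence $\tilde\sigma(\Delta)\equiv1\bmod p$.

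The other factors of $u_\beta$ belong to the primes $\mf q\in S_1$. Their contribution to $u_\beta^2$ lies in $\Z_p^\times$, which settles the case $p=2$. Let $p$ be odd, so that $\Delta\in M'$. For $\mf q$ above $l$ put $n=N_{M'_{\mf q}/\Q_l}(\Delta)$. The factor at $\mf q$ is $n|n|_p$ if $l=p$, and $|n|_l$ otherwise. As an element of $M$, $\Delta$ is the norm of $r_\eta$ from $M\otimes\Q(\mu_p)$. So $n^p$ is a norm from $\Q_l\otimes\Q(\mu_p)$. The $p$-th power of the factor is therefore in $1+p\Z_p$, and so is the factor.
\end{proof}

For large $n$ we now take
\[
B_{\mf q}=\mf q^n\mc O_{M',\mf q}[G]\beta\quad(\mf q\in S_0),\qquad
B_{\mf q}=\mf q^n\mc O_{M',\mf q}[G]\beta^*\quad(\mf q\in S_1).
\]
The resulting groups $U$ are $G$-stable and cofinal. For $M'$ we use $U'=U^G$, so that $B'_{\mf q}=\mf q^n\mc O_{M',\mf q}$. For $\mf q\in S$ the filtration $1+\mf q^iB_{\mf q}$ of $U_{\mf q}$ has induced quotients, so $H^1(G,U_{\mf q})=0$. The definitions give
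\begin{equation}\label{eq:atS}
\phi_{\mf q}=(\phi'_{\mf q})^{\otimes p}\quad(\mf q\in S_0),\qquad
\phi_{\mf q}=|\Delta^2|_{\mf q}^{-1/2}(\phi'_{\mf q})^{\otimes p}\quad(\mf q\in S_1).
\end{equation}

\subsection{Restriction along the diagonal}
We recall Steenrod's power operation \cite{SE} in the language of sheaves. Let $\Pi'$ act on a space $X'$, let $\Pi'\times G$ act on $X$, and let $\pr_g\colon X\to X'$ $(g\in G)$ be $\Pi'$-maps permuted by $G$. The functor $\mc K\mapsto\bigotimes_g\pr_g^{-1}\mc K$ takes bounded complexes of $R$-flat $\Pi'$-sheaves to complexes of $\Pi'\times G$-sheaves. It preserves quasi-isomorphisms, so it passes to the derived categories. Applied to morphisms $R_C[-2n]\to\mc K$, it gives
\[
P\colon H^{2n}_C(X',\Pi';\mc K)\longrightarrow H^{2np}_{\bigcap\pr_g^{-1}C}\Big(X,\Pi'\times G;\bigotimes_g\pr_g^{-1}\mc K\Big).
\]
The map $P$ is not additive. It is natural in the spaces, the supports and $\mc K$. If the action of $G$ is forgotten, $P(\alpha)$ becomes the product of the classes $\pr_g^*\alpha$.

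Let $(\Lambda',\xi')$ be a level in $M'$ and $\mc D'\subset\mc H_{D'}$ a finitely generated submodule, all stable under $\Gamma'=(M')^\times\cap U'$. Give $M$ the product level, and put $D=(D')^p$ and $\mc D=\Delta^\Sigma(\mc D')^{\otimes p}$. Fix $y\in Y'=Y^G$. Let $[y]$ be the class on $Y$ that is supported at $y$ and has integral $1$. Cohomology with supports in $y$ lives in one degree and $G$ preserves the integral, so $[y]$ has a unique $G$-equivariant lift.

\begin{proposition}\label{prop:diag}
There is a linear form $\ell\colon\mc D'\to R$ with the following properties.
\begin{enumerate}
\item[(i)] If $\bt'\in\mc D'$ transforms under $\Gamma'$ as $\omega_{M'}$ does, then $\ell(\bt')=I(\bt')$.
\item[(ii)] If $\bt\in\mc D$ is fixed by $G$ and transforms under $\Gamma'$ as $\omega_M$ does, then
\[
\Theta(\bt)|_{Y'}=\ell^{\otimes p}(\bt/\Delta^\Sigma)\cdot[y]|_{Y'}\quad\text{in }H^{2d}_c(Y'/\Gamma',G;\omega(\bt)).
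\]
\end{enumerate}
\end{proposition}
\begin{proof}
Apply $P$ to $\Xi'$, using the projections $\R\times A_{\Lambda'}^p\to\R\times A_{\Lambda'}$, and follow it by the exterior product of sections. The intersection of the inverse images of $C'$ is $C$. So $P(\Xi')$ and $\Xi$ lie in the same group \eqref{eq:unique}, with $\Pi=\Gamma'\times G$. An element of that group is determined by its non-equivariant restriction to $(1,\infty)\times A_{\Lambda'}^p$. Both classes restrict to the inclusion of $\mc D$. Hence $\Xi=P(\Xi')$, and therefore
\[
\Theta=P(\Theta').
\]

Pull $\Theta'$ back to the connected manifold $Y'/\Gamma'$. It is a compactly supported class of top degree with coefficients in the local system $(\mc D')^\vee\otimes\omega_{M'}$. By Poincar\'e duality it comes from a class supported at $y$. That is, it equals $\ell\otimes[y]'$ for some $\ell\in(\mc D')^\vee$, where $[y]'$ is the class of $y$ in $Y'$. This proves (i).

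By naturality, $\Theta|_{Y'}=\ell^{\otimes p}\otimes P([y]')$. The class $P([y]')$ is the restriction to the diagonal of the external power of $[y]'$ on $(Y')^p$. That power is supported at $y$ and has integral $1/\Delta^\Sigma$ in the normalization for $M$. This proves (ii).
\end{proof}

Since $\ell^{\otimes p}$ is $G$-invariant, it kills the image of $\tau-1$ and takes traces into $pR$.

\subsection{A vanishing lemma at supersingular primes}

\begin{lemma}\label{lem:van}
Let $\varphi$ be a $G$-invariant elementary function on $M$, of level $(\Lambda,\xi)$ and support $x+\Lambda$. Suppose that $\xi=\prod_g\xi_0\circ g$ for a character $\xi_0$. Let $F=\prod_ggF_0$, where $F_0$ is a product of generators of $\mc R(\varphi)$. Suppose that $\widehat H^{-1}(G,\Lambda_{\mf p})\ne0$ for a supersingular prime $\mf p$ of $K$. Then, for the lattice $\Lambda_1=(\tau-1)\Lambda+\mf p\Lambda$ and a connected $D$,
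\[
[F,\varphi]\in(\tau-1)\mc H_D+\mf m\mc H_D .
\]
If $p$ is unramified in $K$ and $x\in\Lambda_{\mf p}$, one may replace $\mf m$ by $p$.
\end{lemma}
\begin{proof}
Put $A_1=A_{\Lambda_1}$. Let $f\colon A_1\to A_\Lambda$ be the natural isogeny and $N$ its kernel. Then $G$ acts trivially on $N$, and $N\subset A_1[\mf p]$ is connected with connected dual. We take for $D$ the connected component of some $A_1[n]$ that contains $f^{-1}(-x)$.

\emph{Step 1.} We work over $\F$. Let $\widehat{\mc O}$ be the completed local ring of $A_1$ at $0$. Local duality identifies the local cohomology of $\Omega^d$ at $0$ with the continuous dual $\Dist(A_1)$ of $\widehat{\mc O}$. Trivialize $\Omega^d$ on $A_1$ and $A_\Lambda$ by invariant forms; these are fixed by $G$. Let $\mu\in\Dist(A_1)$ be the pull-back of the fundamental class of $0\in A_\Lambda$. We claim that
\begin{equation}\label{eq:mu}
\mu\in(\tau-1)\Dist(A_1).
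\end{equation}
By duality it suffices to show that $\mu(b)=0$ for every $b\in\widehat{\mc O}^G$.

Let $\Lambda^-$ and $\Lambda_1^-$ be the kernels of the trace. The module $\widehat H^{-1}(G,\Lambda)=\Lambda^-/(\tau-1)\Lambda$ is the torsion of $\Lambda/(\tau-1)\Lambda$. It is therefore a direct summand, and by hypothesis its $\mf p$-part is non-zero. Hence $\Lambda_1^-\ne\Lambda^-$. The abelian subvariety $A^-=\Lambda_1^-\otimes A$ of $A_1$ thus meets $N$ in a non-trivial connected group. Choose $0\ne\theta\in\Lie(N)\cap\Lie(A^-)$.

The homomorphism $\tau-1\colon A_1\to A^-$ is surjective, hence flat. So the pull-backs $y_1,\dots,y_r$ of local coordinates of $A^-$ at $0$ form a regular sequence in $\widehat{\mc O}$. They generate the ideal $\mc I$ of the fixed subscheme. Let $\theta_1,\dots,\theta_r$ be the basis of $\Lie(A^-)$ dual to these coordinates. Since $\tau z=z+(\tau-1)z$, Taylor's formula gives
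\[
0=\tau^*b-b\equiv\sum_iy_i\,\theta_ib\pmod{\mc I^2}.
\]
The module $\mc I/\mc I^2$ is free over $\widehat{\mc O}/\mc I$ on the $y_i$. So $\theta_ib\in\mc I$ for all $i$. In particular $\theta b$ vanishes on $N$.

The element $\mu$ lies in $\Dist(N)$ and is invariant under translation by $N$. The invariant elements of $\Dist(N)$ form a line. Because the dual of $N$ is connected, $\Dist(N)$ is a local ring, and this line is its socle. It is thus contained in every non-zero ideal. Write $\mu=\mu_1*\theta$ with $\mu_1\in\Dist(N)$. Then $\mu(b)=\mu_1(\theta b)=0$, which proves \eqref{eq:mu}.

\emph{Step 2.} Put $\overline R=\F$, or $\overline R=R/p$ for the last assertion. In the latter case $\mc O_K\otimes\F$ is a product of copies of $\F$. The Hodge filtration of $A_\F$ then has a unique $\mc O_K$-stable lift along each square-zero thickening. By Grothendieck--Messing theory, $A_{\overline R}$ is the constant deformation of $A_\F$ with its $\mc O_K$-action. So \eqref{eq:mu} holds over $\overline R$ in both cases.

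Over $\overline R$, the section $-x$ lifts to a $G$-fixed section $x_1$ of $A_1$. For $\overline R=\F$ this holds because $N$ is connected. In the other case it holds because $x$ has order prime to $\mf p$. Near $-x$ the bundle $\mc P$ has a $G$-invariant generator, namely the product of the conjugates of a local generator of the bundle defined by $\xi_0$. Using this generator and translation by $x_1$, we identify $f^*[1,\varphi]$ equivariantly with a multiple of $\mu$. This proves the lemma for $F=1$.

\emph{Step 3.} Write $F_0=F_1(\partial)F_2(W)$. The function $F_2$ on the fibre extends to a local section $\widetilde F_2$ of $\pi_*\mc O_{E_\Lambda}$. Over $\overline R$, the group $\mc G\times_{A_\Lambda}A_1$ is finite and flat over $\mc G$, with infinitesimal kernel. So $F_1$ lifts to an invariant differential operator $\widetilde F_1$ on this commutative group. The operators $\prod_gg\widetilde F_2$ and $\prod_gg\widetilde F_1$ act on the local cohomology of $f^*\mc F$ at $x_1$ and commute with $G$. Applied in this order, they take $f^*[1,\varphi]$ to $f^*[F,\varphi]$. The latter is therefore in the image of $\tau-1$. Finally, apply the natural map from $f^*\mc F$ to the sheaf of the level $(\Lambda_1,\xi)$.
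\end{proof}

\subsection{Proof of the main theorem}
Fix $U$ as in Subsection~\ref{ss:basis}. We have $g\bt_a=\bt_{ga}$ for $g\in G$, so $\mc L_M$ is $G$-invariant. We must compute its coefficients at $Z(U)^G$.

\medskip\noindent\emph{Step 1: localization.}
Let $M^\times$ act on $(\I_M/U)\times Y$ by $m(a,t)=(a/m,mt)$. The action is free because $\Gamma$ is torsion-free. The quotient $\mc X$ has one component $\mc X_c\cong Y/\Gamma$ for each $c\in Z(U)$, and $G$ acts on $\mc X$. By Hilbert's Theorem~90,
\[
\mc X^G=(M')^\times\backslash\big((\I_M/U)^G\times Y'\big).
\]
So $\mc X^G$ is a finite union of copies of $Y'/\Gamma'$, indexed by
\[
\mc A=(M')^\times\backslash(\I_M/U)^G .
\]

Let $c=[a]$ be a fixed class. The stabilizer $\Pi$ of $aU$ in $M^\times\rtimes G$ is an extension of $G$ by $\Gamma$. It preserves the level of $\bt_a$, the line $R\bt_a$, and the function $\prod t_\sigma$. Using this $\Pi$, we obtain $\Theta(\bt_a)$ as a $G$-equivariant class $\Theta_c$ on $\mc X_c$. By \eqref{eq:vector}, multiplication by $m\in M^\times$ takes $\bt_a$ to $\prod_\sigma\sigma(m)^{-1}\bt_{a/m}$, and it multiplies $\bigwedge dz_\sigma$ by the same scalar. It follows that $\Theta_c$ does not depend on the representative $a$, and that $G$ preserves the integral on $\mc X_c$.

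Let $a\in\mc A$. Since $H^1(G,U_{\mf q})=0$ for $\mf q\in S$, we may assume that $a_{\mf q}\in M'_{\mf q}$ there. By \eqref{eq:atS}, the components of $\phi(a\,\cdot)$ at $S$ are multiples of tensor powers. Choose a fractional ideal $\Lambda'$ of $M'$ such that $(\Lambda')^p$ agrees with the lattice of $\phi_a$ at $S$ and is sufficiently small elsewhere. Then choose $D'$ and $\mc D'$ so large that $\mc D'$ and $\mc D$ contain the finitely many integral vectors used below. This is possible: the vectors for $M$ all have the same support at $S_0$ as $\bt_a$, where every coordinate is non-zero, so they are supported on $(D')^p$.

Let $\ell$ be given by Proposition~\ref{prop:diag}, and put $\lambda_a=\ell^{\otimes p}(\bt_a/\Delta^\Sigma)$. Let $y_a$ be the chosen point on the fixed component $a$. The class
\[
\Theta_c-\sum_{a\in\mc A,\ a\mapsto c}\lambda_a[y_a]
\]
restricts to zero on $\mc X_c^G$. It therefore comes from a compactly supported equivariant class on $\mc X_c\setminus\mc X_c^G$. There $G$ acts freely, so the integral of such a class is $p$ times an integral over the quotient. Hence the coefficient of $\mc L_M$ at $c$ is
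\begin{equation}\label{eq:loc}
\int\Theta_c\equiv\sum_{a\in\mc A,\ a\mapsto c}\lambda_a\pmod p.
\end{equation}

For $a\in\mc A$ the polynomial of Lemma~\ref{lem:ta} has the form $F_a=\prod_ggF_0$, where $F_0$ is the subproduct over the embeddings $\tilde\sigma$. Call $a$ \emph{regular} if the lattice $a^{-1}\mf f$ is cohomologically trivial at every supersingular prime. Lemmas~\ref{lem:ideal} and~\ref{lem:van} show that
\begin{equation}\label{eq:bad}
\text{if $a$ is not regular, then $\lambda_a\in\mf m$, and $\lambda_a\in pR$ in case (c).}
\end{equation}

\medskip\noindent\emph{Step 2: the regular components.}
We examine $a_v$ at each prime $v$ of $M'$ outside $S$.

If $v$ is unramified in $M$, then $H^1(G,U_v)=0$. So $a_v\in(M'_v)^\times U_v$, and regularity imposes no condition. If $v\nmid p$ is ramified, then $a_v\in\varpi^i(M'_v)^\times U_v$ for a unique $i$ with $0\le i<p$, and all these values occur.

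Let $v$ be supersingular and ramified. By Lemma~\ref{lem:ideal}, regularity forces weak ramification. If $m_{\mf P}=0$, regularity at $v$ then means that $a_v\in\varpi^{p-1}(M'_v)^\times U_v$. If $m_{\mf P}>0$, then $a_v^{-1}U_v$ is a $G$-stable coset of the lattice $a_v^{-1}\mf f$. When that lattice is cohomologically trivial, the coset contains a fixed point. So regularity at $v$ means that $a_v\in(M'_v)^\times U_v$ and $m_{\mf P}\equiv1\bmod p$.

If $\mc E=0$ there is thus no regular $a$, and the theorem follows from \eqref{eq:loc} and \eqref{eq:bad}. Assume that $\mc E\ne0$. Then the regular elements of $\mc A$ are uniquely of the form $a=ba'$, with $a'\in Z(U')$ and $b$ in a set of products of powers of uniformizers for which
\begin{equation}\label{eq:b}
\sum_b\psi(b)[b]=\prod_{\mf P}\mc E_{\mf P}.
\end{equation}

In cases (a) and (b) every $a$ is regular. This is clear in case (a). In case (b), $\tau\varpi/\varpi\in1+\mf P$ does not lie in $1+\mf P^2$, whereas $\tau\varepsilon/\varepsilon$ does for every unit $\varepsilon$. Since $\tau a_v/a_v\in1+\mf P^2$, the valuation of $a_v$ is divisible by $p$, and Lemma~\ref{lem:ideal} applies.

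\medskip\noindent\emph{Step 3: the contribution of a regular component.}
Let $a=ba'$. At a supersingular prime $v$, the local factor of $\phi(a\,\cdot)$ is the characteristic function of $(a'_v)^{-1}(1+\mf f'\mf A_v)$. By the choice of $\beta$, it is the tensor power of the local factor of $\phi'(a'\cdot)$. At $S$ we have \eqref{eq:atS}. At the remaining primes, $\phi(a\,\cdot)$ and $\phi'(a'\cdot)^{\otimes p}$ are $G$-invariant integer-valued functions that agree on the diagonal. They therefore differ by the trace of an integer-valued function.

Write $\bt_a/\Delta^\Sigma=\varepsilon[F_a,\varphi]$, where $\varepsilon\in R^\times$ and $\varphi$ agrees with $(\phi'_{a'})^{\otimes p}$ on the diagonal. By Lemma~\ref{lem:R}(i) and (ii), $F_0\in\mc R(\phi'_{a'})^{\otimes p}$, and modulo traces of integral vectors
\[
[F_a,\varphi]\equiv[F_a,(\phi'_{a'})^{\otimes p}].
\]

Let $\mc R$ be a commutative $R$-algebra, with multiplication $\mathrm{mult}\colon\mc R^{\otimes p}\to\mc R$. For $F\in\mc R^{\otimes p}$ we have
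\[
\prod_ggF\equiv\mathrm{mult}(F)^{\otimes p}\quad\text{modulo traces.}
\]
Indeed, the two sides agree on pure tensors, and both are additive modulo traces. In our situation, $\mathrm{mult}$ sends a tangent vector to the sum of its coordinates, which is its trace. It sends a linear form to its restriction to the diagonal. So $\mathrm{mult}(\partial_{\tilde\sigma})=\partial_\sigma$ and $\mathrm{mult}(W_{\tilde\sigma})=W_\sigma$. Hence $[\mathrm{mult}(F_0),\phi'_{a'}]$ is a scalar multiple of $\bt'_{a'}$.

Comparing the scalars by means of \eqref{eq:atS} and $\psi(a')=\psi'(a')^p$, we obtain
\[
\bt_a/\Delta^\Sigma\equiv u_\beta^{-1}\,\frac{c_M}{c_{M'}^{\,p}}\,\psi(b)\,(\bt'_{a'})^{\otimes p}
\]
modulo traces of integral vectors. Proposition~\ref{prop:diag}(i) now gives
\[
u_\beta\,\lambda_{ba'}\equiv\frac{c_M}{c_{M'}^{\,p}}\,\psi(b)\,I(\bt'_{a'})^p\pmod p .
\]
Multiply by $[ba']$ and sum over $b$ and $a'$. By \eqref{eq:b}, the right hand side becomes $\mc E\cdot\ver(\mc L_{M'})$ at level $U$. Together with \eqref{eq:loc}, \eqref{eq:bad} and Lemma~\ref{lem:u}, this proves Theorem~\ref{thm:main}. \qed

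\section{Applications}\label{s5}
In this section $p$ is odd.

\subsection{Congruences between special values}
\begin{corollary}\label{cor:clean}
If every prime that ramifies in $M/M'$ lies above $S$, then
\[
\mc L_M\equiv\ver(\mc L_{M'})\pmod T.
\]
\end{corollary}
\begin{proof}
This is case (a) of Theorem~\ref{thm:main}, with $\mc E=1$.
\end{proof}

When $\Sigma$ is $p$-ordinary, this applies to every $M/M'$ as soon as $S$ is large enough. The congruence is unaffected by untwisting by the $p$-adic avatars of $\psi$ and $\psi'$, since $\psi\circ\ver=(\psi')^p$. It is also unaffected by multiplying $\mc L_M$ and $\mc L_{M'}$ by the powers $\Omega_p^{[M:K]}$ and $\Omega_p^{[M':K]}$ of a $p$-adic period. So it is the transfer congruence for the Katz measures, normalized as in Remark~\ref{rmk:norm}, without the conditions (P) and (C) of \cite{Kim}.

The next statement compares $L$-functions of different degrees, whether or not $p$ is ordinary.

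\begin{corollary}
In the situation of Corollary~\ref{cor:clean}, let $\chi$ and $\chi'$ be characters of $Z_M$ and $Z_{M'}$ of finite order. Suppose that $\eta=\chi^\tau/\chi$ is $G$-invariant and that $\chi\circ\ver=(\chi')^p$. Then
\[
\chi(\mc L_M)\equiv\chi'(\mc L_{M'})^p\pmod p.
\]
\end{corollary}
\begin{proof}
We have $\eta^p=\prod_g\eta^g=1$. Hence $\sum_g\chi(gz)=\chi(z)\sum_{i=0}^{p-1}\eta(z)^i\in pR$ for all $z\in Z_M$, and so $\chi(T)\subset pR$.
\end{proof}

If $\eta\ne1$, the left hand side is a normalized value of the $L$-function of $\psi'$ twisted by an irreducible Artin representation of dimension $p$.

\subsection{CM elliptic curves at supersingular primes}
Let $\mathsf E/\Q$ be an elliptic curve with complex multiplication by $\mc O_K$ and good supersingular reduction at $p$. Let $\psi_{\mathsf E}$ be its Gr\"ossencharacter and $\Omega$ a generator of its period lattice. For a finite extension $M/K$ of absolute discriminant $d_M$, put
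\[
L^*(M)=\frac{|d_M|^{1/4}\,L(\bar\psi_{\mathsf E}\circ N_{M/K},1)}{\Omega^{[M:K]}}.
\]

\begin{corollary}\label{cor:E}
Let $M/K$ be a finite Galois $p$-extension. Then $L^*(M)\in R$. It is a unit if and only if the following three conditions hold.
\begin{enumerate}
\item[(i)] $L(\mathsf E,1)/\Omega$ is a unit.
\item[(ii)] The second ramification groups of $M/K$ above $p$, in the lower numbering, are trivial.
\item[(iii)] $p\nmid\#\mathsf E(\mc O_K/\mf q)$ for each prime $\mf q\nmid p$ of good reduction that ramifies in $M$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $A=\mathsf E$, $\psi=\psi_{\mathsf E}^{-1}$, $(k,j)=(1,0)$ and $\mf f=1$. Let $S_0$ be the set of primes dividing the conductor of $\psi_{\mathsf E}$. Let $S_1=\{\mf t\}$, where $\mf t\nmid p$ is a good prime, unramified in $M$, with $\psi_{\mathsf E}(\mf t)\not\equiv1\bmod p$.

On local units $\psi_{\mathsf E}$ has order prime to $p$, so it stays ramified at every prime of $M$ above $S_0$. Residue degrees in $M/K$ are powers of $p$, so the factors above $\mf t$ in \eqref{eq:interp} are units. Finally $c_M/|d_M|^{1/4}$ is a unit. The augmentation of $\mc L_M$ is therefore $L^*(M)$ up to a unit.

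Write $M/K$ as a tower of cyclic extensions of degree $p$, and apply the augmentation to \eqref{eq:main} at each step. We find that $L^*(M)$ is a unit exactly when $L^*(K)$ and the augmentations of all the factors $\mc E$ are units.

At a ramified prime above a good $\mf q\nmid p$, the augmentation of $\mc E_{\mf P}$ is congruent to a positive power of $1-\psi_{\mathsf E}(\mf q)^{-1}$. Since $p$ is inert in $K$, this is a unit exactly when $p$ does not divide $N_{K/\Q}(\psi_{\mathsf E}(\mf q)-1)=\#\mathsf E(\mc O_K/\mf q)$.

The factors above $p$ are units exactly when every step is unramified or weakly ramified there. By transitivity of the different, this says that $\mf d_{M/K}$ has exponent $2(e-1)$ above $p$, where $e$ is the ramification index. By Hilbert's formula, that is condition (ii).
\end{proof}

Condition (ii) has an algebraic counterpart: weak ramification also governs the Tate cohomology of formal groups \cite{EN}.

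\begin{remark}
The factor $\mc E$ in Theorem~\ref{thm:main} cannot be replaced by a unit. Take $\mathsf E\colon y^2=x^3-x$, for which $L(\mathsf E,1)/\Omega=1/4$, and $p\equiv3\bmod4$. Let $M'$ and $M$ be the first two layers of the cyclotomic $\Z_p$-extension of $\Q(i)$. Their differents over $\Q(i)$ have exponents $2(p-1)$ and $(3p+2)(p-1)$. By Corollary~\ref{cor:E}, $L^*(M')$ is a unit and $L^*(M)$ is not, in agreement with Kurihara's results \cite{Kurihara}. So $\mc L_M$ is not congruent modulo $T(\mf m)$ to any unit multiple of $\ver(\mc L_{M'})$.

The same phenomenon occurs in the tower $M_r=K(\mu_{p^r})$, which underlies the false Tate curve extensions of \cite{Kim}. For $r\ge2$ the different of $M_r/M_{r-1}$ is $(p)$, so the ramification is not weak. When $p$ is inert in $K$ and $\mf f=1$, case (c) of the theorem gives $\mc L_{M_r}\in T$ for every $r\ge2$.
\end{remark}

\end{document}
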